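\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\theoremstyle{remark}
\newtheorem{REM}[THM]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}[1]{\textbf{(#1)}}

\begin{document}

\title[Martingale problems without H\"ormander's condition]{Martingale problems for degenerate operators without H\"ormander's condition: the sharp H\"older threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the martingale problem for $X_0+\frac12\sum a^{ij}X_iX_j$, where $a$ is uniformly elliptic and the vector fields satisfy no rank or bracket condition. If $X_0$ is of class $C^k$, $k\ge1$, and the other fields are of class $C^{k+1}$, the problem is well posed whenever $a$ is H\"older continuous with exponent at least $1/(k+1)$. Uniqueness can fail for every smaller exponent. For smooth fields any positive H\"older exponent therefore suffices, while continuity, and even Dini continuity, does not.
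\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}
Let $X_0,\dots,X_m$ be vector fields on $\R^d$, let $a$ be a field of uniformly elliptic symmetric $m\times m$ matrices, and let $W$ be an $m$-dimensional Brownian motion. We are interested in uniqueness in law for
\begin{equation}\label{SYS}
dZ_t=X_0(Z_t)\,dt+\sum_{i=1}^mX_i(Z_t)\circ dM^i_t,\qquad dM_t=a^{1/2}(Z_t)\,dW_t,
\end{equation}
that is, in the martingale problem for
\begin{equation}\label{GEN}
L=X_0+\frac12\sum_{i,j=1}^m a^{ij}X_iX_j .
\end{equation}
The basic example, where $X_1,\dots,X_m$ are coordinate fields, is the partially degenerate system
\begin{equation}\label{PART}
dv_t=F_1(v_t,x_t)\,dt+a^{1/2}(v_t,x_t)\,dW_t,\qquad dx_t=F_2(v_t,x_t)\,dt .
\end{equation}
It covers Langevin dynamics and oscillator networks with state dependent temperatures, and asset models whose volatility depends on running averages.

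If $a$ is Lipschitz, It\^o's theory gives uniqueness however degenerate the fields are. If the noise acts in every direction, continuity of $a$ is enough, by the theorem of Stroock and Varadhan \cite{SV}. The results between these two cases rest on hypoellipticity. For chains of differential equations under a weak H\"ormander condition, uniqueness was proved for H\"older $a$ by Menozzi \cite{M11}. Continuous coefficients were treated by Brunick \cite{Br}, Priola \cite{P} and Menozzi \cite{M18}, and H\"older drifts by Chaudru de Raynal and Menozzi \cite{CM}. For general H\"ormander fields, the corresponding $L^p$ and Schauder estimates are due to Rothschild and Stein \cite{RS} and Bramanti and Zhu \cite{BZ}. For kinetic equations with measurable coefficients, Hao and Zhang \cite{HZ} recently obtained weak existence. Uniqueness cannot be expected in that generality, by Nadirashvili's example \cite{N}.

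Much less is known once the bracket condition is dropped. The process then need not have a density, and the set of directions reached by the noise may change from one scale to the next. The gradient bounds of Kusuoka and Stroock \cite{KS87} replace the bracket condition by a finite generation condition, but they concern smooth coefficients. The closest result is that of Kulik and Scheutzow \cite{KS20}, who prove uniqueness for non-degenerate delay equations whose diffusion coefficient is H\"older with exponent larger than $1/2$. Their argument applies to \eqref{PART} with Lipschitz drift, since $x$ is then a Lipschitz functional of the path of $v$. We also mention Han's recent theorem \cite{Han} for the stochastic heat equation with non-degenerate H\"older noise coefficient.

This leaves the following problem. \emph{How regular must $a$ be for \eqref{SYS} to be well posed, when the fields are regular but otherwise arbitrary?} To our knowledge, no uniqueness result for general fields was available below the exponent $1/2$. Nor was it known whether continuity of $a$ suffices.

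We solve this problem on the H\"older scale. If $X_0\in C^k$ and $X_1,\dots,X_m\in C^{k+1}$, uniqueness holds for all such fields and all $a\in C^\beta$ if and only if
\[
\beta\ge\frac1{k+1}.
\]
In particular, the Stroock--Varadhan theorem does not extend to \eqref{PART}, even with a $C^\infty$ drift.

Our starting point is the idea of \cite{M18}. The equation is regarded as an ODE perturbed by noise, and is replaced, in a multi-scale tube around a characteristic line, by a frozen proxy. The second derivatives in the noisy directions are then singular integrals for this proxy. In \cite{M18} the proxy is linear, and the H\"ormander condition makes its density non-degenerate. We expand to higher order and perform the singular integral on the space of iterated integrals of the noise, which is non-degenerate whatever the fields are. This lifting goes back to \cite{RS}. The price is a remainder involving the full gradient of the solution, as in the asymptotic strong Feller estimates of Hairer and Mattingly \cite{HM}.

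Two further ingredients give the sharp exponent. First, the second derivatives are bounded by the conditional variance of the solution along the process under study, and these variances are summable. This plays the role of the entropy cost in \cite{KS20}. Second, we reach the endpoint by letting the regularization scale vary in time, in the spirit of the losing estimates of Bahouri and Chemin \cite{BC}.

Section \ref{RES} contains the assumptions and the results. The proxy and three lemmas about it are presented in Section \ref{PROXY}. The second order estimate is established in Section \ref{EST}, and uniqueness is deduced from it in Section \ref{UNIQ}. Section \ref{CEX} gives the counterexample. The three lemmas are proved in Section \ref{TEC}.

\section{Assumptions and Main Results}\label{RES}

\subsection{Notations and Assumptions}
Repeated indices $i,j$ are summed from $1$ to $m$, and $A:B=A^{ij}B^{ij}$. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable.

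For real $k\ge1$, write $k=k_0+\gamma$ with $k_0$ an integer and $\gamma\in(0,1]$. Then $C_b^k$ is the space of functions with bounded derivatives up to order $k_0$, those of order $k_0$ being $\gamma$-H\"older. Thus $C^1_b$ means bounded and Lipschitz. We use the following assumptions.

\begin{trivlist}
\item[\A{S$_k$}] $X_0\in C_b^k$ and $X_1,\dots,X_m\in C_b^{k+1}$.
\item[\A{UE}] The matrix $a(z)$ is symmetric, and there is $\lambda\in(0,1]$ such that $\lambda I\le a(z)\le\lambda^{-1}I$ for all $z$.
\item[\A{H$_\beta$}] There is $C$ such that $|a(z)-a(z')|\le C|z-z'|^\beta$ for all $z,z'$.
\end{trivlist}

A solution of the martingale problem started at $z$ is a law on $C(\R^+,\R^d)$ under which $Z_0=z$ and $f(Z_t)-\int_0^tLf(Z_s)ds$ is a martingale for all $f\in C_c^\infty(\R^d)$. The problem is well posed if there is exactly one solution for each $z$.

\subsection{Main Results}

\begin{THM}\label{MAIN}
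Let $k\ge1$. Under \A{S$_k$}, \A{UE} and \A{H$_\beta$} with $\beta\ge1/(k+1)$, the martingale problem for $L$ is well posed.
\end{THM}

The converse already holds with one noise and $X_1$ constant.

\begin{THM}\label{COUNTER}
Let $\omega$ be a concave modulus of continuity with $\omega(r)\ge\sqrt r$ for small $r$. There are bounded continuous functions $F(t,v)$ and $a(t,v,x)\in[\frac12,\frac32]$ with the following properties.
\begin{itemize}
\item[i)] The function $a$ has modulus of continuity $C\omega$ on $\R^3$.
\item[ii)] If $k\ge1$ and $\omega(r)\ge r^\beta$ for small $r$, with some $\beta<1/(k+1)$, then $F\in C^k_b$.
\item[iii)] The martingale problem for $\partial_t+F\partial_x+\frac12a\,\partial_v^2$ on $\R^3$ has two different solutions started at the origin.
\end{itemize}
\end{THM}

Taking $\omega(r)=r^\beta$ shows that Theorem \ref{MAIN} is optimal for every $k$. Letting $k\to\infty$ in the two theorems gives the smooth case.

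\begin{COR}
For fields in $C_b^\infty$ and $a$ satisfying \A{UE}, well-posedness holds as soon as $a$ is H\"older continuous with some exponent. It can fail for any prescribed concave modulus such that $\omega(r)/r^\beta\to\infty$ as $r\to0$ for all $\beta>0$. This includes the Dini modulus $\omega(r)\sim|\log r|^{-2}$.
\end{COR}

\begin{REM}
In the variables $(v,x)$, the example of Theorem \ref{COUNTER} is a chain of length two of the type considered in \cite{M18}. With $F$ smooth, it satisfies all the hypotheses of that paper except the non-degeneracy of $\partial_vF$. That hypothesis therefore cannot be dropped.
\end{REM}

\begin{REM}
Our assumptions are stable under multiplication of the fields by cut-off functions. By the localization procedure of \cite[Sections 6.6 and 10.1]{SV}, their local versions thus give uniqueness up to explosion. Girsanov's theorem allows one to add a term $c^iX_i$ with bounded measurable $c^i$. Time dependence is included by taking time as a coordinate. Unlike \cite{M18}, we do not treat coefficients that are only measurable in time.
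\end{REM}

\section{Frozen proxy and outline of the argument}\label{PROXY}

In this section only \A{S$_k$} is used. Constants depend on $d,m,k,\lambda$, the norms in \A{S$_k$}, the exponent $p$ and the time horizon.

\subsection{The equation driven by a given martingale}
A continuous $\R^m$-valued martingale $M$ with $M_0=0$ is called \emph{admissible} if $d\langle M\rangle_s=\alpha_s\,ds$ with $\lambda I\le\alpha_s\le\lambda^{-1}I$. We call $\alpha$ its covariance. Let $Z=Z^{z,M}$ be the solution of
\begin{equation}\label{CTRL}
dZ_s=\Big(X_0+\tfrac12\alpha^{ij}_s\,DX_j\,X_i\Big)(Z_s)\,ds+X_i(Z_s)\,dM^i_s,\qquad Z_0=z .
\end{equation}
The coefficients are Lipschitz, so $Z$ exists and is unique. For smooth $f$,
\[
df(Z_s)=\big(X_0f+\tfrac12\alpha^{ij}_sX_iX_jf\big)(Z_s)\,ds+X_if(Z_s)\,dM^i_s .
\]
The Burkholder--Davis--Gundy and Gronwall inequalities give
\begin{equation}\label{FLOW}
\Big\|\sup_{\tau\le s}|Z^{z,M}_\tau-z|\Big\|_p\le C\sqrt s,\qquad
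\Big\|\sup_{\tau\le s}|Z^{z,M}_\tau-Z^{z',M}_\tau|\Big\|_p\le C|z-z'| .
\end{equation}

\subsection{The proxy}
Let $n$ be the least integer with $n\ge k+1$. Give weight $2$ to the letter $0$ and weight $1$ to the letters $1,\dots,m$. Denote by $\|I\|$ the total weight of a word $I=i_1\dots i_l$. With $M^0_s=s$, set
\[
S^{M,I}_s=\int_{0<s_1<\dots<s_l<s}\circ dM^{i_1}_{s_1}\cdots\circ dM^{i_l}_{s_l},\qquad
S^M_s=1+\sum_{1\le\|I\|\le n}S^{M,I}_s\,e_{i_1}\cdots e_{i_l}.
\]
Here $e_0,\dots,e_m$ are non-commuting variables, and words of weight larger than $n$ are set to zero. The elements with constant term $1$ form a group $\G$ with unit $\one$, which is also an affine space.

For $0\le i\le m$, let $Y_i\phi(S)=\frac{d}{d\eta}\phi(Se^{\eta e_i})|_{\eta=0}$. The process $S^M$ solves \eqref{CTRL} on $\G$ with the affine fields $Y_i$ in place of the $X_i$. If $B$ is a Brownian motion with constant covariance $c$, then
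\[
Q^c_s\phi(S)=\E\,\phi(SS^B_s)
\]
is a semigroup with generator $Y_0+\frac12c^{ij}Y_iY_j$.

Fix $z\in\R^d$. Take the Taylor polynomial at $z$ of $X_0$, of degree $k_0$, and those of $X_1,\dots,X_m$, of degree $k_0+1$. Multiply them by $\chi(\cdot-z)$, where $\chi\in C_c^\infty$ is a fixed function equal to $1$ on the unit ball, and call the resulting fields $\tilde X_i$. Define the affine map
\[
\Theta_z(S)=z+\sum_{1\le\|I\|\le n}(\tilde X_{i_1}\cdots\tilde X_{i_l}\mathrm{id})(z)\,S^I .
\]
Its coefficients are bounded uniformly in $z$. Since $n\ge2$, the chain rule gives
\begin{equation}\label{JET}
Y_iY_j(f\circ\Theta_z)(\one)=X_iX_jf(z),\qquad1\le i,j\le m .
\end{equation}

Our proxy is $\Theta_z(S^B_s)$. The words made of zeros describe the characteristic line of $X_0$. The words with one non-zero letter give a multi-scale Gaussian process of the kind used in \cite{M18}. The remaining words are the higher order corrections.

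\begin{LEM}[Tube estimate]\label{TUBE}
For admissible $M$, $p<\infty$ and $s\le1$,
\[
\|Z^{z,M}_s-\Theta_z(S^M_s)\|_p\le Cs^{(k+2)/2}.
\]
\end{LEM}

\begin{LEM}[Singular kernel]\label{IBP}
Let $\lambda I\le c\le\lambda^{-1}I$. For $s>0$ there is a random matrix $H_s$, measurable with respect to $(B_\tau)_{\tau\le s}$, such that $\E H_s=0$, $\|H_s\|_p\le C/s$ for every $p<\infty$, and
\[
Y_iY_jQ^c_s\phi(S)=\E\big[H^{ij}_s\,\phi(SS^B_s)\big],\qquad S\in\G,\ \phi\in C_b^\infty(\G).
\]
\end{LEM}

\begin{LEM}[Comparison]\label{COMP}
Let $p\ge2$, $0<s\le\frac12$ and $\lambda I\le c\le\lambda^{-1}I$. Let $M,M'$ be admissible, with covariances such that $\|\alpha_\tau-c\|_p\le\kappa$ and $\|\alpha'_\tau-c\|_p\le\kappa$ for $\tau\le s$. Then, for $\psi\in C_b^\infty(\R^d)$ with $|\psi|\le1$,
\[
\E\,\psi^2(Z^{z,M'}_s)\le C\Big\{\E\,\psi^2(Z^{z,M}_s)+\big(\kappa\log\tfrac1s\big)^p+\big(1+\|\nabla\psi\|_\infty^2\big)s^{k+2}\Big\}.
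\]
\end{LEM}

\subsection{Where the threshold comes from}
This paragraph is informal and is not used later. Let $u$ solve the backward equation with $a$ mollified at scale $\eps$, and let $g=(X_iX_ju)$. Uniqueness follows if $\eps^\beta g$ is small along any solution.

On a time window of length $h$, the lemmas bound $|g|$ by $h^{-1}$ times the standard deviation of the increment of $u$, plus $h^{k/2}\|\nabla u\|_\infty$. The variances have a bounded sum, so the first term has size $h^{-1/2}$ in mean square. On the other hand, $\nabla u$ has size $\eps^{\beta-1}g$. We therefore need both $\eps^\beta\ll h^{1/2}$ and $h^{k/2}\ll\eps^{1-\beta}$, which is possible when $\beta(k+1)>1$.

\section{Derivation of the second order estimate}\label{EST}

We now work under the hypotheses of Theorem \ref{MAIN}. Since $a$ is bounded, we may take
\[
\beta=\frac1{k+1}.
\]
Fix integers $\ell\ge2/\beta$ and $p>4/\beta$. Fix also $T>0$ and $\varphi\in C_c^\infty((0,T)\times\R^d)$ with $T\|\varphi\|_\infty\le\frac12$. Constants may now depend on these data and on the H\"older norm of $a$. They never depend on the parameters $\theta$ and $\eps_0$ introduced next.

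\subsection{The regularized equation}
For $\theta\in(0,1)$, $\eps_0>0$ and $0\le t\le T+1$, set
\[
K=\theta^{-2k-2},\qquad\eps(t)=\eps_0e^{Kt},\qquad h(t)=\theta^{-2}\eps(t)^{2\beta},\qquad\bar\eps=\eps(T+1).
\]
Given $\theta$, we always take $\eps_0$ so small that
\begin{equation}\label{SMALL}
K\bar\eps^{\,\beta}\le1,\qquad2K\ell\,h(T+1)\le1,\qquad h(T+1)\le h_0,
\end{equation}
where $h_0$ is the constant of Proposition \ref{POINT} below. Then $\bar\eps^{\,\beta}\le\theta$. Moreover, for $t\le T$,
\begin{equation}\label{SLOW}
\eps(s)\le2\eps(t)\quad\text{and}\quad h(s)\le2h(t)\qquad\text{if }t\le s\le t+\ell h(t).
\end{equation}

Let $\rho_\eps$ be a standard mollifier and put $\bar a(t,\cdot)=a*\rho_{\eps(t)}$. This matrix satisfies \A{UE}. We have $|\partial_t\bar a|\le CK\bar\eps^{\,\beta}\le C$, and therefore
\begin{equation}\label{ABAR}
\begin{gathered}
|\bar a(t,\cdot)-a|\le C\eps(t)^\beta,\qquad|\nabla\bar a(t,\cdot)|\le C\eps(t)^{\beta-1},\\
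|\bar a(t,z)-\bar a(t',z')|\le C\big(|t-t'|+|z-z'|^\beta\big).
\end{gathered}
\end{equation}
\emph{Throughout this section, $X_i$ stands for the mollified field $X_i*\rho_{\eps_0}$.} These fields satisfy \A{S$_k$} with the same bounds, so Section \ref{PROXY} applies to them uniformly in $\eps_0$.

Let $u(t,z)$ be the expectation of $\int_t^T\varphi(s,Z_s)ds$ for the diffusion with generator $X_0+\frac12\bar a^{ij}X_iX_j$ started from $z$ at time $t$. Set $u=0$ for $t\ge T$. All coefficients are smooth with bounded derivatives. Hence so is $u$, with bounds that may depend on $\theta$ and $\eps_0$. We have $|u|\le\frac12$ and
\[
\partial_tu+X_0u+\tfrac12\bar a:g=-\varphi,\qquad g:=(X_iX_ju)_{1\le i,j\le m}.
\]
Let $Z$ solve \eqref{CTRL} from a time $t_0\in[0,T]$ on, with an admissible driver of covariance $\alpha$. Put $\Delta_t=\alpha_t-\bar a(t,Z_t)$. Then
\begin{equation}\label{ITO}
du(t,Z_t)=\big(\tfrac12\Delta_t:g-\varphi\big)(t,Z_t)\,dt+dN_t,\qquad dN_t=X_iu(t,Z_t)\,dM^i_t .
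\end{equation}

The following estimate takes the place of the Calder\'on--Zygmund inequality of \cite{M18}.

\begin{THM}\label{SECOND}
There is $\theta_0>0$ such that the following holds for $\theta\le\theta_0$. If
\begin{equation}\label{MIS}
\Big\|\sup_{t_0\le s\le t}|\Delta_s|\Big\|_p\le C_1\eps(t)^\beta\qquad\text{for all }t\in[t_0,T+1],
\end{equation}
then, with a constant $C$ that also depends on $C_1$,
\[
\Gamma(Z):=\Big(\E\int_{t_0}^T\eps(t)^{2\beta}|g(t,Z_t)|^2\,dt\Big)^{1/2}\le C\theta .
\]
\end{THM}

In the proof we use the finite quantities
\[
\Lambda_t=\sup_{s\ge t}\|\nabla u(s,\cdot)\|_\infty,\qquad
\bar\Lambda=\sup_{0\le t\le T}\eps(t)\|\nabla u(t,\cdot)\|_\infty .
\]
Since $\eps(\cdot)$ is increasing, $\eps(t)\Lambda_t\le\bar\Lambda$.

\subsection{Pointwise estimate}

\begin{PROP}\label{POINT}
There is $h_0\in(0,\frac1{2\ell}]$ with the following property. Let $t\le T$, $z\in\R^d$ and $h\le h_0$. Let $M$ be admissible, and put $\kappa=\sup_{\tau\le\ell h}\|\alpha_\tau-\bar a(t,z)\|_p$. Then
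\begin{align*}
|g(t,z)|^2\le{}&\frac C{h^2}\Big\{\sup_{s\le\ell h}\E\big|u(t+s,Z^{z,M}_s)-u(t,z)\big|^2+\big(\kappa\log\tfrac1h\big)^p\Big\}\\
&+C\big(1+\Lambda_t^2h^k\big).
\end{align*}
\end{PROP}

\begin{proof}
\emph{Step 1: dyadic decomposition of the singular integral.}
Let $B$ be a Brownian motion with the frozen covariance $c=\bar a(t,z)$, and write $\hat Z=Z^{z,B}$. Set $\phi_s=u(t+s,\Theta_z(\cdot))$ and
\[
w_s=\big(Y_iY_jQ^c_s\phi_s(\one)\big)_{i,j}=\E\big[H_s\,\phi_s(S^B_s)\big].
\]
By \eqref{JET} and the smoothness of $u$, we have $w_s\to g(t,z)$ as $s\to0$.

Write $Q^c_{2s}=Q^c_sQ^c_s$ and apply Lemma \ref{IBP} at time $s$. By the Markov property, $w_{2s}=\E[H_s\phi_{2s}(S^B_{2s})]$. Lemma \ref{TUBE} then gives
\[
w_{2s}-w_s=\E\Big[H_s\big(u(t+2s,\hat Z_{2s})-u(t+s,\hat Z_s)\big)\Big]+O\big(\Lambda_ts^{k/2}\big).
\]
We expand the increment by \eqref{ITO}. The martingale part is orthogonal to $H_s$. Since $\E H_s=0$, we may replace $\varphi$ by $\varphi-\varphi(t,z)$, so this term contributes $O(\sqrt s)$. Finally, \eqref{FLOW} and \eqref{ABAR} give $\|c-\bar a(t+\tau,\hat Z_\tau)\|_4\le C\tau^{\beta/2}$. Hence
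\[
|w_{2s}-w_s|\le C\int_s^{2s}\tau^{\beta/2-1}\|g(t+\tau,\hat Z_\tau)\|_2\,d\tau+C\sqrt s+C\Lambda_ts^{k/2}.
\]
In the same way, for any constant $u_0$,
\[
|w_h|\le Ch^{-1}\|u(t+h,\hat Z_h)-u_0\|_2+C\Lambda_th^{k/2}.
\]
We sum over $s=h/2,h/4,\dots$ and take squares. Let $\nu$ be the probability on $[0,h]$ with density proportional to $\tau^{\beta/2-1}$, and let $R=1+\Lambda_t^2h^k$. We obtain
\begin{equation}\label{ONE}
\begin{split}
|g(t,z)|^2\le{}&Ch^{-2}\,\E|u(t+h,\hat Z_h)-u_0|^2+CR\\
&+Ch^\beta\int_0^h\E|g(t+\tau,\hat Z_\tau)|^2\,\nu(d\tau).
\end{split}
\end{equation}
Since $\Lambda_t$ is non-increasing, \eqref{ONE} holds with the same $R$ at every point $(t',z')$ with $t'\ge t$, the covariance being frozen at that point. It is trivial for $t'\ge T$.

\emph{Step 2: iteration.}
Choose $h_0$ so that $Ch_0^\beta\le\frac12$ in \eqref{ONE}. Taking $u_0=0$ and the supremum over all later points, we get
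\begin{equation}\label{CRUDE}
\sup_{t'\ge t}\|g(t',\cdot)\|_\infty^2\le C(h^{-2}+R).
\end{equation}
Now take $u_0=u(t,z)$ and use \eqref{ONE} $\ell$ times in succession, always with this $u_0$. The last remainder is at most $Ch^{\ell\beta}(h^{-2}+R)\le CR$, by \eqref{CRUDE} and $\ell\beta\ge2$. Thus
\begin{equation}\label{HYB}
|g(t,z)|^2\le Ch^{-2}\sup_{s,M'}\E\big|u(t+s,Z^{z,M'}_s)-u(t,z)\big|^2+CR .
\end{equation}
The supremum is over $s\in[h,\ell h]$ and over piecewise frozen drivers $M'$. These are the admissible martingales for which there are deterministic times $0=s_0<s_1<\dots<s_l=s$, $l\le\ell$, such that
\[
\alpha'_\tau=\bar a\big(t+s_i,Z^{z,M'}_{s_i}\big)\qquad\text{for }\tau\in[s_i,s_{i+1}).
\]

\emph{Step 3: change of driver.}
By \eqref{FLOW} and \eqref{ABAR}, each such $M'$ satisfies $\|\alpha'_\tau-c\|_p\le Ch^{\beta/2}$. Apply Lemma \ref{COMP} to $\psi=u(t+s,\cdot)-u(t,z)$, with $\kappa+Ch^{\beta/2}$ in place of $\kappa$. Since $p\beta/2>2$,
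\begin{equation}\label{NEG}
\big(h^{\beta/2}\log\tfrac1h\big)^p\le Ch^2 .
\end{equation}
Inserting the result in \eqref{HYB} proves the proposition.
\end{proof}

\subsection{Integration along the process}

\begin{LEM}\label{INTEG}
Under \eqref{MIS}, $\Gamma(Z)\le C\theta+C\theta^{-k}\bar\Lambda$.
\end{LEM}

\begin{proof}
Write $\Gamma=\Gamma(Z)$ and introduce the increasing process
\[
A_t=\langle N\rangle_t+\int_{t_0}^t\big(1+|\Delta_s|\,|g(s,Z_s)|\big)\,ds .
\]
By \eqref{MIS} and the Cauchy--Schwarz inequality, $\E\int_{t_0}^{T+1}|\Delta_s||g(s,Z_s)|ds\le C\Gamma$. Since $u$ is bounded, It\^o's formula for $u^2$ gives
\begin{equation}\label{ENERGY}
\E A_{T+1}\le C(1+\Gamma).
\end{equation}
Fix $t\in[t_0,T]$ and $h=h(t)$. It\^o's formula for $(u-u(t,Z_t))^2$ gives, for $s\le\ell h$,
\[
\E\big[|u(t+s,Z_{t+s})-u(t,Z_t)|^2\,\big|\,\F_t\big]\le C\,\E\big[A_{t+\ell h}-A_t\,\big|\,\F_t\big].
\]

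Conditionally on $\F_t$, the driver $M_{t+\cdot}-M_t$ is admissible. We may therefore apply Proposition \ref{POINT} at $(t,Z_t)$. By \eqref{FLOW} and \eqref{ABAR}, the corresponding value $\kappa_t$ of $\kappa$ satisfies
\[
\kappa_t^p\le Ch^{p\beta/2}+C\,\E\Big[\sup_{t_0\le s\le t+\ell h}|\Delta_s|^p\,\Big|\,\F_t\Big].
\]
We have $\eps(t)^\beta=\theta h^{1/2}\le h^{\beta/2}$. Hence \eqref{MIS} and \eqref{SLOW} give $\E\kappa_t^p\le Ch^{p\beta/2}$. With \eqref{NEG}, we obtain
\[
\E|g(t,Z_t)|^2\le Ch^{-2}\,\E[A_{t+\ell h}-A_t]+C\big(1+\Lambda_t^2h^k\big).
\]

Multiply by $\eps(t)^{2\beta}=\theta^2h$. Because $\beta(k+1)=1$, we have $\eps(t)^{2\beta}h^k=\theta^{-2k}\eps(t)^2$. Using also $\eps(t)^\beta\le\theta$,
\[
\eps(t)^{2\beta}\,\E|g(t,Z_t)|^2\le\frac{C\theta^2}{h(t)}\,\E\big[A_{t+\ell h(t)}-A_t\big]+C\theta^2+C\theta^{-2k}\bar\Lambda^2 .
\]
For fixed $s$, the set of $t$ such that $t\le s\le t+\ell h(t)$ has measure at most $\ell h(s)$. On this set $h(t)\ge h(s)/2$, by \eqref{SLOW}. Integrating in $t$, and using Fubini's theorem and \eqref{ENERGY}, we get
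\[
\Gamma^2\le C\theta^2(1+\Gamma)+C\theta^{-2k}\bar\Lambda^2 .
\]
As $\Gamma$ is finite, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{SECOND}}
It remains to bound $\bar\Lambda$. Let $Z$ be the regularized diffusion started from $z$ at time $t\le T$. Its driver has covariance $\bar a(s,Z_s)$. Thus $\Delta=0$, and Lemma \ref{INTEG} applies to $Z$.

Let $Z'$ solve \eqref{CTRL} \emph{with the same driver}, starting from $z'$ at time $t$. Applying \eqref{ITO} to both processes gives
\begin{align*}
u(t,z')-u(t,z)={}&\E\int_t^T\big(\varphi(s,Z'_s)-\varphi(s,Z_s)\big)\,ds\\
&-\frac12\,\E\int_t^T\big(\bar a(s,Z_s)-\bar a(s,Z'_s)\big):g(s,Z'_s)\,ds .
\end{align*}
We use \eqref{FLOW} and \eqref{ABAR}, divide by $|z-z'|$, and let $z'\to z$. Since $g$ is bounded and continuous,
\[
|\nabla u(t,z)|\le C+C\int_t^T\eps(s)^{\beta-1}\|g(s,Z_s)\|_2\,ds .
\]
Now $\eps(t)/\eps(s)=e^{-K(s-t)}$. The Cauchy--Schwarz inequality therefore gives
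\[
\eps(t)|\nabla u(t,z)|\le C\bar\eps+CK^{-1/2}\,\Gamma(Z).
\]
Here $K^{-1/2}=\theta^{k+1}$ and $\bar\eps\le\theta^{1/\beta}=\theta^{k+1}$. By Lemma \ref{INTEG}, taking the supremum over $(t,z)$,
\[
\bar\Lambda\le C\theta^{k+1}+C\theta\bar\Lambda .
\]
For $\theta$ small enough this yields $\bar\Lambda\le C\theta^{k+1}$. Lemma \ref{INTEG} then gives $\Gamma\le C\theta$ for every process satisfying \eqref{MIS}. \qed

\section{Derivation of Theorem \ref{MAIN} from the second order estimate}\label{UNIQ}

The coefficients of $L$ are bounded and continuous, so solutions exist \cite[Section 6.1]{SV}.

Consider any solution started at $z$. On an extension of the probability space, it solves the It\^o form of \eqref{SYS} \cite[Section 4.5]{SV}. In other words, $Z=Z^{z,M}$ for the original fields, with an admissible $M$ of covariance $a(Z_t)$.

Let $Z'$ solve \eqref{CTRL} with the same $M$ and $z$, and with the mollified fields of Section \ref{EST}. The fields $X_0$, $X_i$ and the matrices $DX_i$, $i\ge1$, are Lipschitz. The coefficients of the two equations therefore differ by at most $C\eps_0$, and
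\[
\Big\|\sup_{t\le T+1}|Z_t-Z'_t|\Big\|_p\le C\eps_0 .
\]
For $Z'$ we have $\Delta_t=a(Z_t)-\bar a(t,Z'_t)$, so that
\[
|\Delta_t|\le C|Z_t-Z'_t|^\beta+C\eps(t)^\beta .
\]
Thus \eqref{MIS} holds, with $C_1$ independent of $\theta$ and $\eps_0$. By \eqref{ITO} and Theorem \ref{SECOND},
\begin{align*}
\Big|\E\int_0^T\varphi(t,Z_t)\,dt-u(0,z)\Big|
&\le C\eps_0+\frac12\,\E\int_0^T|\Delta_t|\,|g(t,Z'_t)|\,dt\\
&\le C\eps_0+C\,\Gamma(Z')\le C\theta .
\end{align*}

The function $u$ does not depend on the chosen solution, and $\theta$ is arbitrarily small. Hence all solutions started at $z$ give the same value to $\E\int_0^T\varphi(t,Z_t)dt$. Since $T$ and $\varphi$ are arbitrary and the paths are continuous, they have the same one-dimensional marginals. This holds for every $z$, which implies uniqueness \cite[Section 6.2]{SV}. \qed

\section{Non-uniqueness below the threshold}\label{CEX}

We now prove Theorem \ref{COUNTER}. The drift of $x$ oscillates rapidly in $v$ with mean zero. The process spends slightly more time where $a$ is small, and we let the position of these regions depend on the sign of $x$. After averaging, $x$ is subject to a repulsive drift and a Peano phenomenon occurs. The counterexamples of \cite{CM} are also of Peano type, but there the drift itself fails to be Lipschitz.

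\subsection{The coefficients}
Let $\chi\in C_c^\infty((0,1))$ satisfy $0\le\chi\le1$ and $\int\chi^2\ge\frac12$. Let $\psi$ be smooth and odd, with $|\psi|\le1$ and $\psi=1$ on $[1,\infty)$. For $j\ge j_0$, set
\begin{gather*}
t_j=\frac1j,\qquad\tau_j=t_j-t_{j+1},\qquad\chi_j(t)=\chi\Big(\frac{t-t_{j+1}}{\tau_j}\Big),\\
r_j=2^{-j},\qquad\delta_j=\omega(r_j),\qquad\eta_j=\frac{\delta_j\tau_j}{100\,j},\qquad b_j=\frac{50\,r_j}{\delta_j\tau_j}.
\end{gather*}
Since $\delta_j\to0$ and $\delta_j\ge2^{-j/2}$ for large $j$, we can take $j_0$ so large that $\delta_j\le\frac12$ and $r_j\le\eta_j\le\tau_j$ for $j\ge j_0$. Define
\[
F=\sum_{j\ge j_0}b_j\,\chi_j(t)\cos\frac v{\eta_j},\qquad
a=1-\sum_{j\ge j_0}\delta_j\,\chi_j(t)\,\psi\Big(\frac x{r_j}\Big)\cos\frac v{\eta_j}.
\]
In each sum the terms have disjoint supports. As $b_j\to0$, the function $F$ is bounded and continuous.

The $j$-th term of $a$ varies between two points $z,z'$ by at most $C\delta_j\min(1,|z-z'|/r_j)$. By concavity of $\omega$, this is at most $C\omega(|z-z'|)$. At most two terms enter $a(z)-a(z')$, which proves i).

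The $C_b^k$ norm of the $j$-th term of $F$ is at most
\[
Cb_j\eta_j^{-k}\le Cj^{3k+2}\,2^{-j}\,\omega(2^{-j})^{-(k+1)}.
\]
This is summable under the hypothesis of ii), which proves ii).

\subsection{One step of amplification}
Consider any solution of the martingale problem whose first coordinate starts at or before $t_{j+1}$. We use this coordinate as time. Then $v$ is a martingale with $d\langle v\rangle_t=a\,dt$, and $dx_t=F\,dt$. For $t\in[t_{j+1},t_j]$, put
\[
I_1(t)=\int_{t_{j+1}}^ta\,\chi_j\cos\frac{v_s}{\eta_j}\,ds,\qquad
I_2(t)=\int_{t_{j+1}}^ta\,\chi_j^2\cos\frac{2v_s}{\eta_j}\,ds .
\]
Apply It\^o's formula to $-2\eta_j^2\chi_j(t)\cos(v/\eta_j)$. It expresses $I_1$ as a term bounded by $C\eta_j^2$ plus a martingale with bracket at most $C\eta_j^2\tau_j$. The same holds for $I_2$. By Doob's inequality, the event
\[
\Omega_j=\Big\{\sup|I_1|\le j\eta_j,\ \sup|I_2|\le j\eta_j\Big\}
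\]
has probability at least $1-C/j^2$, where $C$ depends only on $\chi$. Note that $j\eta_j=\delta_j\tau_j/100$.

Writing $F=aF+(1-a)F$, we have on $[t_{j+1},t_j]$
\begin{equation}\label{DEC}
x_t=x_{t_{j+1}}+b_jI_1(t)+b_j\delta_j\int_{t_{j+1}}^t\chi_j^2\,\psi\Big(\frac{x_s}{r_j}\Big)\cos^2\frac{v_s}{\eta_j}\,ds .
\end{equation}
Suppose that $\Omega_j$ holds and that $x_{t_{j+1}}\ge2r_j$. Then $|b_jI_1|\le r_j/2$. The last integral in \eqref{DEC} is non-negative as long as $x$ stays above $r_j$. Consequently $x_t\ge\frac32r_j$ on the whole interval, and $\psi(x_t/r_j)=1$ there. Since $\frac12\le a\le\frac32$,
\[
\int_{t_{j+1}}^{t_j}\chi_j^2\cos^2\frac{v_s}{\eta_j}\,ds
\ge\frac13\Big(\int_{t_{j+1}}^{t_j}a\chi_j^2\,ds+I_2(t_j)\Big)
\ge\frac13\Big(\frac{\tau_j}4-\frac{\tau_j}{100}\Big)=\frac{2\tau_j}{25}.
\]
The last term of \eqref{DEC} at $t=t_j$ is therefore at least $4r_j$. We have shown that, on $\Omega_j$,
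\begin{equation}\label{AMP}
x_{t_{j+1}}\ge2r_j\quad\Longrightarrow\quad x_{t_j}\ge4r_j=2r_{j-1}.
\end{equation}
As $\psi$ is odd, the same implication holds for $-x$.

\subsection{Conclusion}
Increase $j_0$ so that $\sum_{j\ge j_0}C/j^2\le\frac14$. For $J\ge j_0$, let $P_J^\pm$ be a solution started at $(t_{J+1},0,\pm2r_J)$. Apply \eqref{AMP} for $j=J,\dots,j_0$, and recall that $F=0$ for $t\ge t_{j_0}$. If $x^*$ denotes the third coordinate after one unit of time, then
\[
P^\pm_J\big[\pm x^*\ge4r_{j_0}\big]\ge\tfrac34 .
\]
The coefficients are bounded and continuous. Hence the laws $P^\pm_J$ are tight, and their limit points $P^\pm$ solve the martingale problem started at the origin. The two events above are closed, so the inequalities pass to the limit. They are also disjoint, so $P^+\ne P^-$. \qed

\section{Proofs of the technical results}\label{TEC}

\subsection{Proof of Lemma \ref{TUBE}}
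All derivatives of the fields $\tilde X_i$ are bounded uniformly in $z$. By Taylor's formula and boundedness, for all $y$ and all $i,j\ge1$,
\begin{gather*}
|X_0-\tilde X_0|(y)+|DX_j\,X_i-D\tilde X_j\,\tilde X_i|(y)\le C|y-z|^k,\\
|X_i-\tilde X_i|(y)\le C|y-z|^{k+1}.
\end{gather*}
Let $\tilde Z$ solve \eqref{CTRL} with the fields $\tilde X_i$ and the same $z$ and $M$. By \eqref{FLOW} and the Burkholder--Davis--Gundy and Gronwall inequalities,
\[
\|Z_s^{z,M}-\tilde Z_s\|_p\le C\big(s\cdot s^{k/2}+s^{1/2}\cdot s^{(k+1)/2}\big)\le Cs^{(k+2)/2}.
\]

Next we iterate the Stratonovich formula
\[
f(\tilde Z_s)=f(z)+\sum_{i=0}^m\int_0^s\tilde X_if(\tilde Z_\tau)\circ dM^i_\tau,
\]
starting from $f=\mathrm{id}$. This shows that $\tilde Z_s-\Theta_z(S^M_s)$ is a finite sum of integrals
\[
\int_{0<s_1<\dots<s_l<s}(\tilde X_{i_1}\cdots\tilde X_{i_l}\mathrm{id})(\tilde Z_{s_1})\circ dM^{i_1}_{s_1}\cdots\circ dM^{i_l}_{s_l},\qquad\|I\|\ge n+1 .
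\]
Convert these to It\^o form. Each correction replaces one or two martingale integrations by a time integration with a bounded integrand. In $L^p$, a martingale integration gives a factor $s^{1/2}$ and a time integration gives a factor $s$. Every term is therefore $O(s^{(n+1)/2})$, and $n+1\ge k+2$. \qed

\subsection{Proof of Lemma \ref{IBP}}
By left invariance, it is enough to treat $S=\one$. The substitution $e_0\mapsto se_0$, $e_i\mapsto\sqrt s\,(c^{1/2})_{ij}e_j$ defines an automorphism of $\G$. It reduces the statement to $s=1$ and $c=I$, the weight being transformed into $s^{-1}c^{-1/2}H_1c^{-1/2}$. We consider this case and write $S_t=S^B_t$.

We use the probabilistic form of H\"ormander's theorem \cite[Section 4]{Hai}. Consider a Stratonovich equation on a vector space, with smooth coefficients whose derivatives grow at most polynomially. Assume that the solution, its derivatives in the initial point, and its inverse Jacobian have moments of all orders, uniformly on bounded time intervals. Assume also that the noise fields, together with their iterated brackets with the drift and noise fields, span the space at every point. Then the inverse of the Malliavin matrix of the solution at time $1$ has moments of all orders.

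In the Lie algebra generated by $e_0,\dots,e_m$, let $\mathfrak h$ be the ideal generated by $e_1,\dots,e_m$. The process $U_t=e^{-te_0}S_t$ solves
\[
dU_t=(U_te_0-e_0U_t)\,dt+U_te_i\circ dB^i_t .
\]
The fields of this equation are tangent to the subgroup $\exp\mathfrak h$, and they are polynomial in exponential coordinates. The flow is $U\mapsto e^{-te_0}US_t$. In these coordinates, the flow and its inverse are polynomial in $\log U$ and in the iterated integrals of $B$, so the moment conditions hold.

The right invariant field $U\mapsto e_0U$ commutes with all left invariant fields. The iterated brackets described above are thus the left invariant fields associated with
\[
[e_{i_1},[\dots,[e_{i_{l-1}},e_{i_l}]\dots]],\qquad i_l\ge1 .
\]
These elements span $\mathfrak h$. Hence $\xi=\log U_1$, which lies in a finite sum of Wiener chaoses, is smooth and non-degenerate in the sense of Malliavin.

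Set $\hat\phi(\xi)=\phi(e^{e_0}e^\xi)$. Since $e^{-e_0}e^{\eta e_i}e^{\eta'e_j}e^{e_0}$ belongs to $\exp\mathfrak h$,
\[
Y_iY_jQ^I_1\phi(\one)=\partial_\eta\partial_{\eta'}\,\E\,\phi\big(e^{\eta e_i}e^{\eta'e_j}S_1\big)\Big|_{\eta=\eta'=0}=\E\big[(D_{ij}\hat\phi)(\xi)\big],
\]
where $D_{ij}$ is a differential operator on $\mathfrak h$ with polynomial coefficients. By the integration by parts formula for non-degenerate vectors \cite[Proposition 2.1.4]{Nu}, this equals $\E[H_1^{ij}\hat\phi(\xi)]$, with $H_1^{ij}$ independent of $\phi$ and in every $L^p$. Taking $\phi=1$ gives $\E H_1=0$. \qed

\subsection{Proof of Lemma \ref{COMP}}
Let $\Psi=(\psi\circ\Theta_z)^2$. This function is smooth, takes values in $[0,1]$, and has Lipschitz constant at most $C\|\nabla\psi\|_\infty$. For $0\le\tau\le s$, put
\[
y(\tau)=\E\big[Q^c_{s-\tau}\Psi(S^M_\tau)\big].
\]
By It\^o's formula, $y$ is absolutely continuous and
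\[
\dot y(\tau)=\tfrac12\,\E\big[(\alpha_\tau-c)^{ij}\,Y_iY_jQ^c_{s-\tau}\Psi(S^M_\tau)\big].
\]
Let $q$ be the exponent conjugate to $p$. Since $\Psi^q\le\Psi$, Lemma \ref{IBP} and H\"older's inequality give
\[
|Y_iY_jQ^c_{s-\tau}\Psi|\le\frac C{s-\tau}\,\big(Q^c_{s-\tau}\Psi\big)^{1/q}.
\]
A second use of H\"older's inequality yields
\[
|\dot y(\tau)|\le\frac{C\kappa}{s-\tau}\,y(\tau)^{1-1/p}.
\]
Set $\delta=s^{2k+4}$. Differentiate $(y+\eta)^{1/p}$, integrate over $[0,s-\delta]$, and let $\eta\downarrow0$. We get
\[
\big|y(s-\delta)^{1/p}-y(0)^{1/p}\big|\le C\kappa\log\tfrac1s .
\]
Over a time $\delta$, the increments of $S^M$ and $S^B$ are $O(\sqrt\delta)$ in $L^2$. Hence
\[
\big|y(s-\delta)-\E\Psi(S^M_s)\big|\le C\|\nabla\psi\|_\infty\,s^{k+2}.
\]

The same two estimates hold for $M'$, and the initial value $y(0)=Q^c_s\Psi(\one)$ is the same for both drivers. Therefore
\[
\E\Psi(S^{M'}_s)\le C\Big\{\E\Psi(S^M_s)+\big(\kappa\log\tfrac1s\big)^p+\|\nabla\psi\|_\infty s^{k+2}\Big\}.
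\]
Finally, for either driver, Lemma \ref{TUBE} shows that $\psi(Z_s)$ and $\psi(\Theta_z(S_s))$ differ in $L^2$ by at most $C\|\nabla\psi\|_\infty s^{(k+2)/2}$. This gives the stated inequality. \qed

\end{document}
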